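\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}\newcommand{\cT}{\mathcal T}\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}\newcommand{\cZ}{\mathcal Z}
\newcommand{\jet}{\mathsf D}\newcommand{\MM}{\mathbb M}
\allowdisplaybreaks

\begin{document}
\title[Thin-film droplets of arbitrary shape]{Classical solutions for Newtonian and shear-thinning droplets of arbitrary shape, and stability of self-similar spreading in every dimension}
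\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on the thin-film equation $h_t+\nabla\cdot(m\nabla\Delta h)=0$ with zero contact angle on a substrate of any dimension. First, the free-boundary problem is locally well-posed for droplets of arbitrary smooth shape and size, and the contact line is smooth for positive times. This holds for Newtonian liquids with slip, $m=h^n+\kappa h^3$, for all $1\le n<3$ including the resonant value $n=\frac32$. It also holds for shear-thinning liquids of Carreau type without any slip. Second, for all $1\le n<3$ the source-type self-similar solution is asymptotically stable under non-radial perturbations, and the distance between the contact line and an expanding sphere tends to zero in the unscaled variables. For nonlinear mobility on a two-dimensional substrate, classical solutions with zero contact angle were previously known only for $m=h^2$ and close to a planar traveling wave. The proofs rest on a splitting of the non-symmetric linearized operator into a fourth-order and a second-order part that dissipate the same quadratic form.
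\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The Spreading Droplet as a Classical Free-Boundary Problem}
We study the problem
\begin{subequations}\label{TFE}
\begin{align}
\partial_th+\nabla\cdot(m\nabla\Delta h)&=0&&\text{in }\{h>0\},\label{TFEa}\\
h=|\nabla h|&=0&&\text{on }\partial\{h>0\},\label{TFEb}\\
\lim\,h^{-1}m\,\nabla\Delta h\cdot\mathbf n&=V_{\mathbf n}&&\text{on }\partial\{h>0\},\label{TFEc}
\end{align}
\end{subequations}
for the height $h(t,x)\ge0$ of a viscous droplet on the substrate $\R^d$. The physical dimension is $d=2$. Condition \eqref{TFEb} expresses perfect wetting. Condition \eqref{TFEc} says that the contact line $\partial\{h>0\}$, with unit normal $\mathbf n$ and normal velocity $V_{\mathbf n}$, moves with the liquid.

For a Newtonian liquid without slip one has $m=h^3$, and a moving contact line would dissipate energy at an infinite rate \cite{HS}. We treat two standard remedies.
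\begin{itemize}
\item[(N)] \emph{Newtonian liquids with slip:} $m=h^n+\kappa h^3$ with $1\le n<3$ and $\kappa\ge0$. Navier slip is the case $n=2$. We put $\alpha:=1$.
\item[(S)] \emph{Shear-thinning liquids without slip} \cite{AG02,WS}: $m=h^3\Phi(h^2|\nabla\Delta h|^2)$. Here $\Phi\in C^\infty([0,\infty))$ is positive and nondecreasing. For some $\alpha>1$, the function $s^{(1-\alpha)/2}\Phi(s)$ has a finite positive limit as $s\to\infty$, and all its $s\partial_s$-derivatives are bounded for $s\ge1$. We put $n:=2+\frac1\alpha$.
\end{itemize}
Case (S) describes a liquid that is Newtonian at small stress and follows a power law at large stress, as in Carreau's model.

\medskip
For $m=h$, classical solutions were constructed by Giacomelli, Kn\"upfer, and Otto \cite{GKO} for $d=1$, and by John \cite{John} and Seis \cite{Seis} for all $d$. Nonlinear mobilities are harder, since solutions are then singular at the contact line. For $d=1$, Giacomelli, Gnann, Kn\"upfer, and Otto \cite{GGKO} treated $m=h^2$, and Gnann and Wisse \cite{GW} reached $m=h^n$ with $n\in(1,3)\setminus\{\frac32\}$. Both papers concern small perturbations of an explicit profile on a half-line. Taranets and Chugunova \cite{TC} recently proved uniqueness for $d=1$ in a class of solutions with prescribed local structure at the contact points. For $d\ge2$ and nonlinear mobility, the only result on classical solutions of \eqref{TFE} known to us is due to Gnann and Petrache \cite{GP}, who treat $m=h^2$ near a planar traveling wave. Nonzero contact angles are considered in \cite{Deg}. For power-law liquids and $d=1$, weak solutions are constructed in \cite{AG04}, and strong solutions near a wedge in \cite{GLN}.

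The long-time behavior for $m=h^n$ is expected to be given by the source-type solution of Bernis, Peletier, and Williams \cite{BPW} and Ferreira and Bernis \cite{FB}. This is well understood for $n=1$ \cite{CT,MMS,MS,G15,Seis}, where the rescaled equation is a gradient flow with a symmetric linearization; see also \cite{GI}. For $n\ne1$ that structure is lost and the profile is not explicit. Bernoff and Witelski \cite{BW} computed the spectrum numerically for $d=1$.

\medskip
Starting from \cite{GW}, we remove the restrictions to one dimension, to small perturbations of a special solution, to $n\ne\frac32$, and to Newtonian liquids (Theorem~\ref{thm:wp}). We then prove that the source-type solution is stable in every dimension and for all $1\le n<3$ (Theorem~\ref{thm:stab}). Non-Newtonian films and compactly supported droplets are both left open in \cite{GW}.

\subsection{Notation}
The relation $a\lesssim b$ means $a\le Cb$, where $C$ may depend on $m$, on the reference droplet, and on the order of differentiation. We write $a\sim b$ for two-sided bounds. The name of a function space inside a formula stands for some element of that space, possibly vector- or matrix-valued. Functions are real, except that spaces are complexified in statements on resolvents and spectra.

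\subsection{Outline}
In \S\ref{sec:setting} we fix the free boundary, define the spaces, and state the results. In \S\ref{sec:linear} we treat the linearized problem: resolvent estimates in \S\ref{sec:res}, Lipschitz bounds in \S\ref{sec:lip}, and the spectrum at the source-type solution in \S\ref{sec:spec}. The nonlinear problem is solved in \S\ref{sec:nonlinear}, and \S\ref{sec:concl} comments on the underlying structure.

\section{Setting and Main Results}\label{sec:setting}
\subsection{Derivation of the Nonlinear Cauchy Problem}
\subsubsection{Droplets}
Let $\Omega\subset\R^d$ be bounded and open with smooth boundary. Fix $\delta\in C^\infty(\overline\Omega)$ with $0<\delta<\frac12$ in $\Omega$, such that $\{\delta<2\delta_0\}\cong(0,2\delta_0)\times\partial\Omega$ is a collar on which $\delta$ is the distance to $\partial\Omega$. Put
\[
\partial_\delta:=\nabla\delta\cdot\nabla,\qquad D:=\delta\partial_\delta,\qquad\gamma:=\min\{1,\tfrac3n-1\}\in(0,1].
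\]
We use four weights:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|ccc}
&1\le n<\frac32&n=\frac32&\frac32<n<3\\ \hline
\rho&\delta^2&\delta^2|\ln\delta|^{2/3}&\delta^{3/n}\\
\eps:=\delta^3\rho^{-n}&\delta^{3-2n}&|\ln\delta|^{-1}&1\\
\omega:=\rho^{n+2}\delta^{-6}&\delta^{2n-2}&\delta|\ln\delta|^{7/3}&\delta^{6/n-3}\\
\vartheta&\delta^{3/2-n}&|\ln\delta|^{-1}&1
\end{array}
\]
In all three cases
\begin{equation}\label{weights}
\omega,\ \omega^{-1}\in L^1(\Omega),\qquad\delta\lesssim\eps\lesssim\vartheta\lesssim1,\qquad(\delta\omega)^{-1/2}\lesssim\vartheta\delta^{-\gamma},\qquad\rho^2\delta^{-3}=\eps\omega.
\end{equation}

Let $\cZ$ be a finite set that generates, over $C^\infty(\overline\Omega)$, the smooth vector fields tangent to $\partial\Omega$. In the collar one may think of $D$ and the derivatives along $\partial\Omega$. A product of $|I|$ fields from $\cZ$ is denoted by $Z^I$. Define
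\[
\cS:=\{f:Z^If\in L^\infty(\Omega)\text{ for all }I\},\qquad\cS_c:=\cS\cap C(\overline\Omega),\qquad\cS_0:=\{f\in\cS_c:f|_{\partial\Omega}=0\}.
\]
Interpolation on the cylinder with coordinates $(\ln\delta,y')$, $y'\in\partial\Omega$, gives
\begin{equation}\label{symbols}
\cS_c=C^\infty(\overline\Omega)+\cS_0,\qquad Z\cS_0\subset\cS_0,\qquad\delta\nabla\cS_c\subset\cS_0.
\end{equation}
Each weight $w$ above satisfies $Zw\in w\cS$ for $Z\in\cZ$.

We call $h_*$ a \emph{droplet} on $\Omega$ if
\begin{equation}\label{droplet}
h_*/\rho\in\cS_c,\qquad h_*/\rho>0\text{ on }\overline\Omega,\qquad V_*:=h_*^{-1}m_*\nabla\Delta h_*\in\cS_c,
\end{equation}
where $m_*$ is the mobility evaluated at $h_*$. For example, $a\rho$ is a droplet for every $a\in C^\infty(\overline\Omega)$ that is positive on $\overline\Omega$.

\subsubsection{The source-type solution}
By \cite{BPW} for $d=1$ and \cite{FB} for $d\ge2$, after rescaling there is a radial function $U\in C^1(\R^d)$, smooth and positive in the unit ball $B_1$ and zero outside, such that
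\begin{equation}\label{profile}
U^{n-1}\nabla\Delta U=y\quad\text{in }B_1,\qquad\lim_{|y|\uparrow1}U/\rho\in(0,\infty).
\end{equation}
Since $U^{1-n}\lesssim\rho\delta^{-3}$, scaled interior estimates give $|\nabla^iU|\lesssim\rho\delta^{-i}$ for all $i$. As $U$ is radial, it is a droplet on $B_1$. In case (N) we set
\begin{equation}\label{selfsim}
R(t):=(1+(nd+4)t)^{\frac1{nd+4}},\qquad\tau:=\ln R,\qquad h(t,x)=R^{-d}u(\tau,x/R).
\end{equation}
Then \eqref{TFEa} becomes
\begin{equation}\label{rescaled}
\partial_\tau u+\nabla\cdot\big((u^n+\kappa e^{-d(3-n)\tau}u^3)\nabla\Delta u-yu\big)=0,
\end{equation}
and $U$ is a steady state if $\kappa=0$.

To treat both equations at once we write the flux as $j=m\nabla\Delta h-\sigma xh$. Either $\sigma=0$ and $h_*$ is an arbitrary droplet, or $\sigma=1$, $m=h^n$, and $h_*=U$. In the second case the $\kappa$-term of \eqref{rescaled} will be added as a perturbation.

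\subsubsection{The nonlinear Cauchy problem}
Let $\xi$ be a complete smooth vector field on $\R^d$ that equals the outer unit normal on $\partial\Omega$, and let $\Theta_s$ be its flow. Choose $k>0$ so large that
\[
W:=kh_*-\xi\cdot\nabla h_*>0\quad\text{in }\Omega.
\]
For $h_*=U$ we take $\xi=y$ and $k=\frac4n$, which is allowed because $U$ is radially decreasing (Lemma~\ref{lem:profile}). We have $W=\partial_\delta h_*+\rho\cS$, so that $\delta W/\rho\in\cS_c$ is positive on $\overline\Omega$. By \eqref{symbols},
\begin{equation}\label{W}
\frac{\delta\nabla W}{W}=\gamma\nabla\delta+\cS_0,\qquad\frac{\delta^2\nabla^2W}{W}=-\gamma(1-\gamma)\nabla\delta\otimes\nabla\delta+\cS_0,\qquad W^2\sim\eps\delta\omega.
\end{equation}

We describe $h$ by a function $\phi(t,y)$ on $\Omega$ through
\begin{equation}\label{transform}
X(t,y):=\Theta_{\phi(t,y)}(y),\qquad h(t,X(t,y))=e^{k\phi(t,y)}h_*(y),
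\end{equation}
with $h=0$ outside $X(t,\Omega)$. This is a variant of the von Mises transforms in \cite{GP,GW,Seis}. If $\phi$ is small in $W^{1,\infty}$, then $X$ is bi-Lipschitz with $\nabla X=\nabla\Theta_\phi\,(I+\xi\otimes\nabla\phi)$. Differentiating \eqref{transform} in $t$ and along $\xi$ yields
\[
(\partial_th)\circ X=\frac{e^{k\phi}W\partial_t\phi}{1+\xi\cdot\nabla\phi}.
\]
We therefore take as our unknown
\[
v:=\int_0^\phi e^{ks}\det\nabla\Theta_s(y)\,ds.
\]
Then $\phi$ is a smooth function of $(y,v)$, and $\det\nabla X\,(\partial_th)\circ X=W\partial_tv$. In particular $\int h=\int h_*+\int Wv$. By Piola's identity, $\partial_th+\nabla\cdot j=0$ turns into
\begin{equation}\label{CP}
\partial_tv=\cF(v):=-W^{-1}\nabla\cdot J(v),\qquad J(v):=\operatorname{adj}(\nabla X)\,(j\circ X),\qquad v|_{t=0}=v^{(0)}.
\end{equation}
We abbreviate
\[
\jet v:=(v,\nabla v,\delta\nabla^2v,\delta^2\nabla^3v),\qquad Bv:=W^{-2}\nabla\cdot(W^2\nabla v),\qquad A:=-\cF'(0).
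\]

\begin{lemma}[Structure of the flux]\label{lem:structure}
We have $J(v)=\frac\rho\eps P(\cdot,\jet v)$, where the maps $p\mapsto P(\cdot,p)$ and $(p_0,p_1)\mapsto\eps^{-1}P(\cdot,p_0,p_1,0,0)$ are smooth near $0$ with values in $\cS$. Moreover
\begin{equation}\label{linflux}
J'(0)v=\MM\big(\nabla(WBv)+\Delta W\,\nabla v\big)+\tfrac\rho\eps\big(\eps\cS\,v+\delta\cS\,\nabla v\big).
\end{equation}
Here $m_*\rho^{-n}\in\cS_c$ is positive on $\overline\Omega$, and the symmetric matrix $\MM\ge m_*I$ satisfies
\begin{equation}\label{MM}
\MM=m_*\big(I+(\alpha-1)\nabla\delta\otimes\nabla\delta+\cS_0\big).
\end{equation}
\end{lemma}

\begin{proof}
By the chain rule, $(\nabla\Delta h)\circ X$ is a sum of terms
\begin{equation}\label{chain}
c(y,v,\nabla v)\,\partial^ih_*\prod_l\partial^{1+i_l}v,\qquad i_l\ge1,\quad i+\sum_li_l\le3,
\end{equation}
with smooth $c$. Since $\partial^ih_*\in\rho\delta^{-i}\cS$, this sum has the form $\rho\delta^{-3}P_1(\cdot,\jet v)$ with $P_1$ smooth into $\cS$.

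The terms with an empty product gain a factor $\eps$, because
\begin{equation}\label{third}
\partial^ih_*\in\eps\rho\delta^{-3}\cS\qquad(i\le3).
\end{equation}
This is clear if $i\le2$ or $n>\frac32$. Otherwise we are in case (N). Modulo $\rho\delta^{-2}\cS$, a third derivative of $h_*$ is a smooth multiple of $\partial_\delta\Delta h_*$, which by \eqref{droplet} lies in $\rho^{1-n}\cS=\eps\rho\delta^{-3}\cS$.

Next, $\rho^{-n}\,m\circ X$ is a smooth $\cS$-valued function of $\jet v$. In case (N) this is immediate. In case (S), $P_1(\cdot,0)$ tends to a nonzero multiple of $\nabla\delta$ at $\partial\Omega$. Near $\partial\Omega$ the argument $s$ of $\Phi$ is therefore comparable to $\rho^4\delta^{-6}$, which tends to $\infty$, and $\rho^3(\rho^4\delta^{-6})^{(\alpha-1)/2}=\delta^3=\rho^n$ by the choice of $n$. Since $\rho^{n+1}\delta^{-3}=\rho/\eps$, the statements on $P$ and $m_*$ follow.

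Let $\MM$ be the derivative of $j$ with respect to $\nabla\Delta h$ at $h_*$. In case (N) it is $m_*I$. In case (S) it is $m_*(I+2s\Phi'\Phi^{-1}e\otimes e)$, where $e$ is the direction of $\nabla\Delta h_*$, and $2s\Phi'/\Phi\to\alpha-1$ as $s\to\infty$. This gives \eqref{MM}.

To first order, $X=y+v\xi$ and $h=h_*+Wv$. Using $\Delta(Wv)=WBv+v\Delta W$ and collecting the terms in which $v$ is not differentiated, we get
\[
J'(0)v=\MM\big(\nabla(WBv)+\Delta W\nabla v\big)+\big[j_*(\xi\cdot\nabla v)-\xi(j_*\cdot\nabla v)\big]+v\,J'(0)1,
\]
where $j_*$ is the flux of $h_*$. By the first part, $J'(0)1\in\rho\cS$. If $\sigma=1$, then $j_*=0$. If $\sigma=0$, then $j_*$ is parallel to $\nabla\delta$ modulo $\frac\rho\eps\delta\cS$, while $\xi=-\nabla\delta+\delta\cS$. So the bracket lies in $\frac\rho\eps\delta\cS\nabla v$.
\end{proof}

\subsection{Norms and Spaces}
\subsubsection{Weighted Sobolev spaces}
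Cover $\Omega$ by $\Omega_0:=\{\delta>\delta_0/2\}$ and the shells $\Omega_i:=\{2^{-i-1}<\delta/\delta_0<2^{1-i}\}$, $i\ge1$. On the cylinder these shells are translates of each other. For integers $K\ge0$ we define $\cH^K$, $\cY^K$, and $\cV^K$ by finiteness of
\[
\|f\|_{\cH^K}^2:=\sum_{|I|\le K}\int_\Omega\omega|Z^If|^2,\qquad\|f\|_{\cY^K}^2:=\sup_i\sum_{|I|\le K}\int_{\Omega_i}\frac{|Z^If|^2}{\delta},\qquad\|v\|_{\cV^K}:=\|\jet v\|_{\cH^K}.
\]
Commuting $Z$ with $\jet$ shows that $v\in\cV^K$ if and only if $Z^Iv\in\cV^0$ for $|I|\le K$. With $\cT P:=W^{-1}\nabla\cdot(\frac\rho\eps P)$ we put
\[
\cE^0:=\eps^{-1}\cH^0+\cT\cH^0,\qquad\cE^K:=\{e:Z^Ie\in\cE^0\text{ for }|I|\le K\}.
\]
Sums of spaces are normed by the infimum over all decompositions. Note that $\cT P=\eps^{-1}(c\,\delta\nabla\cdot P+\cS P)$ with $c,1/c\in\cS$. Hence $\cS\cE^K\subset\cE^K$, $\cH^K\subset\cE^K$, and $\cT\cH^K\subset\cE^K$. Finally, $\cM$ is the space with norm
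\[
\|\mu\|_\cM^2:=\int_\Omega\rho^n\big(\delta^{-2}|\mu|^2+|\nabla\mu|^2\big).
\]

Cut-off functions $\chi(\delta/\eta)$ are bounded in $\cS$ uniformly in $\eta$. They show that $C_c^\infty(\Omega)$ is dense in $\cE^K$ and in $\cM$. Since $(\rho/\eps)^2=\rho^n\omega$, we then have $W\cE^0=\cM'$. The same cut-offs give
\begin{equation}\label{ibp}
\int_\Omega\nabla\cdot G=0\qquad\text{if }\ \nabla\cdot G,\ G/\delta\in L^1(\Omega).
\end{equation}
This justifies all integrations by parts over $\Omega$ below.

\begin{lemma}\label{lem:embed}
We have $\cY^K\subset\cH^K\subset\vartheta\delta^{-\gamma}\cY^K$, and in particular
\begin{equation}\label{gain}
\delta\cH^K\subset\vartheta\cY^K.
\end{equation}
Furthermore, $\cV^K$ embeds into $\cH^{K+1}$, $\cY^K$, and $C([0,\delta_0];H^K(\partial\Omega))$, and compactly into $\cH^K$.
\end{lemma}

\begin{proof}
The squared $\cH^K$-norm is comparable to the sum of the squared shell norms with the summable weights $(\delta\omega)|_{\Omega_i}$. With \eqref{weights} this gives the first assertions. The inclusion $\cV^K\subset\cH^{K+1}$ is clear. The next two follow by applying
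\begin{equation}\label{trace}
\|v(\delta_1,\cdot)-v(\delta_2,\cdot)\|_{L^2(\partial\Omega)}^2\lesssim\int_{\delta_1}^{\delta_2}\frac{d\delta}\omega\int_{\{\delta_1<\delta<\delta_2\}}\omega|\nabla v|^2
\end{equation}
to $Z^Iv$. A bound in $\cY^K$ makes the tails in $\cH^K$ uniformly small, so compactness follows from Rellich's theorem.
\end{proof}

\subsubsection{Spaces with Lipschitz control}
For a fixed integer $K>\frac d2+1$ we define the Banach spaces
\begin{gather*}
\cU:=\{v\in\cV^{K+1}:\nabla v\in\cY^K,\ \ \delta\nabla^2v,\ \delta^2\nabla^3v\in\vartheta\cY^K\},\\
\cP:=\cH^{K+1}\cap\vartheta\cY^K,\qquad\cR:=\eps^{-1}\cP+\cT\cP.
\end{gather*}
Then $\|\jet v\|_{L^\infty}\lesssim\|v\|_\cU$ and $\cU\subset\cV^K\subset\cR\subset\cE^{K+1}$. We call a small $v^{(0)}\in\cU$ \emph{compatible} if $\cF(v^{(0)})\in\cV^K$. No smallness of $\cF(v^{(0)})$ is required.

\subsection{The Main Results}
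\subsubsection{Well-posedness and asymptotic stability}
The following lemma, proved in \S\ref{sec:nonest}, shows that compatibility is a mild condition.

\begin{lemma}[Compatible data]\label{lem:data}
\textup{(i)} Every neighborhood of $0$ in $\cU$ contains compatible data.

\textup{(ii)} Consider case \textup{(N)} with $n>\frac76$, and suppose that $\kappa=0$ or $n<\frac{12}5$. Let $h_*=U$, or $h_*=a\rho$ with $a\in C^\infty(\overline\Omega)$ positive. Then $\cF$ maps a neighborhood of $0$ in $C^{K+7}(\overline\Omega)$ smoothly into $\cV^K$. In particular $v^{(0)}=0$ is compatible.
\end{lemma}

\begin{theorem}[Well-posedness]\label{thm:wp}
Let $d\ge1$, let $m$ be as in \textup{(N)} or \textup{(S)}, let $h_*$ be any droplet, and let $\sigma=0$. There is an open ball $\cO\subset\cU$ around $0$ such that for every compatible $v^{(0)}\in\cO$ problem \eqref{CP} has, for some $T>0$, a solution
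\[
v\in C([0,T];\cO)\cap C^1([0,T];\cV^K)
\]
with the following properties.
\begin{enumerate}
\item The function $h$ given by \eqref{transform} is a classical solution of \eqref{TFE}.
\item There is no other solution of \eqref{CP} with $\partial_tv,\jet v\in C([0,T];L^\infty(\Omega))$.
\item With respect to the metric $\|v-\tilde v\|_\cU+\|\cF(v)-\cF(\tilde v)\|_{\cV^K}$, the time $T$ is locally uniform and $v^{(0)}\mapsto v(t)$ is locally Lipschitz.
\item We have $v\in C^\infty((0,T];\cV^i)$ for all $i$. Hence the contact line is a $C^\infty$ hypersurface of space-time for $t>0$.
\end{enumerate}
\end{theorem}

The limit in \eqref{TFEc} is uniform, with $\mathbf n$ extended as the normal of the hypersurfaces $X(t,\{\delta=\text{const}\})$. For Navier slip, the theorem applies to every initial height $p^{3/2}$, where $p\in C^\infty(\overline\Omega)$ is positive in $\Omega$ and $p=0\ne|\nabla p|$ on $\partial\Omega$.

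For the second theorem let $\sigma=1$ and $h_*=U$, and write $\cF_\kappa$ for the map \eqref{CP} formed with the mobility $h^n+\kappa h^3$.

\begin{theorem}[Stability of self-similar spreading]\label{thm:stab}
Let $d\ge1$ and consider case \textup{(N)}, $1\le n<3$, with $\kappa=0$ or $d(3-n)>1$. There are $e_0,\nu>0$, depending only on $d,n,K$, with the following property. Suppose that $\int Wv^{(0)}=0$ and
\[
\mathfrak e:=\kappa+\|v^{(0)}\|_\cU+\|\cF_\kappa(v^{(0)})\|_{\cV^K}\le e_0.
\]
Then \eqref{TFE} has a global classical solution $h$ whose initial value is given by $v^{(0)}$. In the variables \eqref{selfsim} it is unique in the class of Theorem~\ref{thm:wp}\,(2). There is $x_0\in\R^d$ with $|x_0|\lesssim\mathfrak e$ such that for all $t\ge0$
\begin{equation}\label{height}
\sup_{x\in\R^d}\Big|R^dh(t,x)-U\Big(\frac{x-x_0}{R}\Big)\Big|\lesssim\mathfrak e\,R^{-1-\nu}.
\end{equation}
Written as radial graphs, the contact line and the sphere $\{|x-x_0|=R(t)\}$ differ by $O(\mathfrak eR^{-\nu})$ in $H^K(\partial B_1)$.
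\end{theorem}

\subsubsection{Discussion}
The condition $\int Wv^{(0)}=0$ says that we compare $h$ with the source-type solution of equal mass. Other masses follow by scaling. In the range of Lemma~\ref{lem:data}\,(ii) we have $\mathfrak e\lesssim\kappa+\|v^{(0)}\|_{C^{K+7}}$. The case $d=n=2$ with $\kappa>0$ is the full Navier-slip model, and a small $\kappa$ means that the droplet is thin compared with the slip length. Without the shift $x_0$ the rate in \eqref{height} is $R^{-1}$, which is attained by translates of the source-type solution.

In \cite{GW} the Lipschitz bound comes from maximal $L^p$-regularity with several weights, after the singular expansion at the contact line has been subtracted. This requires the first exponent of the expansion to exceed $\frac1p$, and that exponent vanishes at $n=\frac32$. We use a single weight and no expansion. The evolution is solved for $\partial_tv$ in the energy space, and $v$ is recovered from a nonlinear elliptic problem.

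\subsubsection{Further questions}
Our data are more regular than those in \cite{GW}, so the half-line result there is not a special case of ours. We do not treat pure power laws, for which $\Phi(0)=0$ and the equation also degenerates inside the droplet. We prove neither uniqueness among weak solutions nor convergence to $U$ for large data.

\section{The Linear Problem}\label{sec:linear}
Throughout this section $f:=\partial_\delta v$.

\subsection{The Resolvent Equation}\label{sec:res}
Put
\[
(v,w)_W:=\int_\Omega W^2(\nabla v\cdot\nabla\overline w+v\overline w),\qquad Hv:=W(v-Bv).
\]

\begin{lemma}\label{lem:H}
The map $H:\cV^0\to\cM$ is an isomorphism, and $\int Wv\,\overline{Hw}=(v,w)_W$.
\end{lemma}

\begin{proof}
Boundedness and the identity follow from \eqref{W} and \eqref{ibp}. The identity gives injectivity. By density it remains to solve $Hv=\mu$ for $\mu\in C_c^\infty(\Omega)$ with $\|v\|_{\cV^0}\lesssim\|\mu\|_\cM$.

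Solve the equation on $\{\delta>\eta\}$ with the Neumann condition. For the moment all integrals are over this set, and constants do not depend on $\eta$. Testing with $Wv$ gives
\begin{equation}\label{Henergy}
\|v\|_W^2\lesssim\|v\|_{\cH^0}\|\mu\|_\cM.
\end{equation}
We have $\nabla(\delta\omega)=(2p\nabla\delta+\cS_0)\omega$ with $p:=\min\{n-\frac12,\gamma\}>0$. Testing with Rellich's multiplier $\delta\omega f$ therefore gives
\[
\int\delta\omega f\,Bv=\int\omega\big(p|\nabla v|^2+2(\gamma-p)f^2+\cS_0\nabla v\cdot\nabla v\big)+\frac12\int_{\{\delta=\eta\}}\delta\omega|\nabla v|^2.
\]
The $\cS_0$-term is absorbed near $\partial\Omega$ and bounded by $C\|v\|_W^2$ elsewhere. On the left we insert $Bv=v-\mu/W$ and use $\delta^2\omega\lesssim W^2$ and $\delta^2\omega W^{-2}\sim\rho^n\delta^{-2}$. This yields $\|\nabla v\|_{\cH^0}\lesssim\|\mu\|_\cM+\|v\|_W$. By \eqref{trace} the same bound holds for $\|v\|_{\cH^0}$, and \eqref{Henergy} removes the term $\|v\|_W$.

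As $\eta\to0$ we obtain a solution on $\Omega$ with $\|(v,\nabla v)\|_{\cH^0}\lesssim\|\mu\|_\cM$. Interior elliptic estimates on balls of radius comparable to $\delta$, applied to $v$ minus its mean, then bound $\delta\nabla^2v$ and $\delta^2\nabla^3v$.
\end{proof}

\begin{lemma}[Coercivity]\label{lem:garding}
There are $\lambda_0,c_0>0$ such that for all $v\in\cV^0$
\[
\Re\langle WAv,\overline{Hv}\rangle+\lambda_0\|v\|_W^2\ge c_0\|v\|_{\cV^0}^2.
\]
\end{lemma}

\begin{proof}
We may take $v$ real. We write $\simeq$ for equality up to terms bounded by
\[
C\|v\|_{\cV^0}\big\||v|+\theta|\nabla v|+\theta\delta|\nabla^2v|\big\|_{\cH^0},
\]
where $\theta\ge0$ is bounded and tends to $0$ at $\partial\Omega$. The second factor is a compact seminorm on $\cV^0$. By Ehrling's lemma such terms are at most $\eta\|v\|_{\cV^0}^2+C_\eta\|v\|_W^2$ for every $\eta>0$.

Let $\mu:=-WBv$. By \eqref{W} and \eqref{linflux},
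\begin{equation}\label{split}
\langle WAv,Hv\rangle=-\int J'(0)v\cdot\nabla Hv\simeq\int\MM\nabla\mu\cdot\nabla\mu+\gamma(1-\gamma)\int\frac W{\delta^2}\,\MM\nabla v\cdot\nabla\mu.
\end{equation}
Since $D\ln\rho^n\to\min\{2n,3\}>1$ at $\partial\Omega$, Hardy's inequality shows that the first integral on the right controls $\|\mu\|_\cM^2$, up to an interior $L^2$-norm of $\mu$. By Lemma~\ref{lem:H} it controls $\|v\|_{\cV^0}^2$ up to admissible errors. If $n\le\frac32$, then $\gamma=1$ and we are done.

Let $n>\frac32$. We show that the last integral in \eqref{split} is nonnegative up to admissible errors. Put $\varpi:=m_*W^2\delta^{-3}\sim\delta\omega$ and $\tilde D:=D+\gamma$. Integrating by parts and using \eqref{W} and \eqref{MM}, we find
\begin{equation}\label{second}
\int\frac W{\delta^2}\,\MM\nabla v\cdot\nabla\mu\simeq\int\varpi\big(\delta Bv+(1-\gamma)f+(\alpha-1)(\tilde D+1)f\big)Bv.
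\end{equation}
Since $\delta\nabla(m_*\delta^{-3})\in\cS_0$, we have $\int\varpi g\,Bv\simeq-\int\varpi\nabla g\cdot\nabla v$ for $g\in\{f,Df\}$. Since $\delta\nabla\varpi=(2\gamma\nabla\delta+\cS_0)\varpi$, the operator $\tilde D$ is skew-symmetric for the weight $\varpi/\delta$, up to multiplication by $\cS_0$. Finally, up to terms that produce admissible errors,
\[
\delta\nabla f=(\tilde D-\gamma)\nabla v,\qquad\delta\nabla(\tilde D+1)f=(\tilde D-\gamma)\big(\tilde D\nabla v+f\nabla\delta\big).
\]
These three facts give
\begin{align*}
\int\varpi f\,Bv&\simeq\gamma\int\frac\varpi\delta|\nabla v|^2,\\
\int\varpi\,\big((\tilde D+1)f\big)\,Bv&\simeq\int\frac\varpi\delta\big(\tilde D\nabla v+f\nabla\delta\big)\cdot(\tilde D+\gamma)\nabla v\simeq\int\frac\varpi\delta\big(|\tilde D\nabla v|^2+\gamma f^2\big).
\end{align*}
As $0<\gamma<1$ and $\alpha\ge1$, all three contributions to \eqref{second} have the right sign.
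\end{proof}

\begin{proposition}[Resolvent estimate]\label{prop:res}
For $K\ge0$ and $\Re\lambda\ge\lambda_0$, the operator $\lambda+A:\cV^K\to\cE^K$ is an isomorphism, and
\begin{equation}\label{resolvent}
|\lambda|\|v\|_{\cE^K}+\|v\|_{\cV^K}\lesssim\|(\lambda+A)v\|_{\cE^K}.
\end{equation}
Hence $-A$ generates an analytic semigroup on $\cE^K$, with dense domain $\cV^K$ and compact resolvent.
\end{proposition}

\begin{proof}
Let $e\in\cE^0$. By Lemma~\ref{lem:garding} and the Lax--Milgram theorem there is a unique $v\in\cV^0$ with
\[
\lambda(v,w)_W+\langle WAv,\overline{Hw}\rangle=\langle We,\overline{Hw}\rangle\qquad\text{for all }w\in\cV^0,
\]
and $\|v\|_{\cV^0}\lesssim\|e\|_{\cE^0}$ uniformly in $\lambda$. By Lemma~\ref{lem:H} this identity means $(\lambda+A)v=e$. The equation then bounds $\lambda v$, which settles $K=0$.

By Lemma~\ref{lem:structure}, $A$ belongs to the class of operators $\eps^{-1}\sum_{i\le4}\cS\,\delta^{(i-1)_+}\nabla^i$. Such operators map $\cV^K$ to $\cE^K$, and the class is stable under commutators with $Z\in\cZ$. The flow of $Z$ acts boundedly on $\cV^0$ and $\cE^0$. If $A$ is conjugated by this flow, the difference quotients form a bounded family in the same class. So $Ze\in\cE^0$ implies $Zv\in\cV^0$, and $(\lambda+A)Zv=Ze+[A,Z]v$. Induction on $K$ gives \eqref{resolvent}. The last assertion follows from \cite[Proposition~2.1.11]{Lun} and Lemma~\ref{lem:embed}.
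\end{proof}

\subsection{Higher Regularity at the Contact Line}\label{sec:lip}

\begin{proposition}[Elliptic regularity]\label{prop:lip}
For $\lambda\ge\lambda_0$, the operator $\lambda+A:\cU\to\cR$ is an isomorphism.
\end{proposition}

\begin{proof}
The operator is bounded by Lemma~\ref{lem:structure} and injective by Proposition~\ref{prop:res}. Given $P_0,P_1\in\cP$, that proposition yields $v\in\cV^{K+1}$ with $(\lambda+A)v=\eps^{-1}P_0+\cT P_1$. We must show $v\in\cU$, which only concerns the collar.

By Lemma~\ref{lem:embed}, $v$ and its first tangential derivatives lie in $\cY^K$. By \eqref{gain}, the space $\vartheta\cY^K$ contains $\delta\jet v$. It also contains every entry of $\delta\nabla^2v$ and $\delta^2\nabla^3v$ that involves a tangential derivative. So it suffices to prove
\begin{equation}\label{goal}
f\in\cY^K,\qquad Df,\ D^2f\in\vartheta\cY^K.
\end{equation}

\textbf{The normal flux.} The field $G:=J'(0)v-\frac\rho\eps P_1$ lies in $\frac\rho\eps\cH^{K+1}$ and has divergence $W(\eps^{-1}P_0-\lambda v)$. Let $\mathfrak a$ be the volume element of the collar. Applying \eqref{gain} to the tangential part of the divergence, we get
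\[
\partial_\delta(\mathfrak a\,G\cdot\nabla\delta)\in\frac{\rho\vartheta}{\eps\delta}\cY^K.
\]
Up to a logarithm, $\rho\vartheta/\eps$ is a positive power of $\delta$. Thus $\mathfrak aG\cdot\nabla\delta$ has a limit in $L^2(\partial\Omega)$ as $\delta\to0$. The limit is zero because $\int\rho^{-n}|G|^2<\infty$. Integrating from $\delta=0$ gives $J'(0)v\cdot\nabla\delta\in\frac\rho\eps\vartheta\cY^K$.

\textbf{An ordinary differential equation.} In $\frac\eps\rho J'(0)v$ the coefficients of $v$ and $\nabla v$ lie in $\eps\cS$, by Lemma~\ref{lem:structure}. Hence we may discard all terms listed before \eqref{goal}. What remains of the normal component of \eqref{linflux} is $(\MM\nabla\delta\cdot\nabla\delta)(Wf''+3W'f'+3W''f)$, where $'=\partial_\delta$. Therefore
\begin{equation}\label{ode}
D^2f+(3\gamma-1+\cS_0)Df-a_0f=:g\in\vartheta\cY^K,\qquad a_0:=-3\delta^2W''/W.
\end{equation}
We claim that, for constants $\beta_1>\gamma$ and $\beta\ge0$, this can be written as
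\begin{equation}\label{factor}
(D+\beta_1)(D-\beta\vartheta)f=g+\cS_0\,Df+\cS_0\,\vartheta f.
\end{equation}
\begin{itemize}
\item If $n>\frac32$, then $a_0=3\gamma(1-\gamma)+\cS_0$. The polynomial $\zeta^2+(3\gamma-1)\zeta-3\gamma(1-\gamma)$ is negative at $\zeta=0$ and at $\zeta=-\gamma$. So it has roots $-\beta_1<-\gamma$ and $\beta>0$.
\item If $n<\frac32$, then $a_0\in\eps\cS\subset\vartheta\cS_0$ by \eqref{third}. We take $(\beta_1,\beta)=(2,0)$.
\item If $n=\frac32$, then $\rho^{1/2}\rho'''\to-\frac43$, so that $h_*'''/\rho'''\in\cS_c$ by \eqref{droplet}. By l'H\^opital's rule its boundary value is that of $h_*/\rho$. Hence $a_0/\vartheta$ has the same limit as $-3\delta^2\rho'''/(\vartheta\rho')$, which is $2$. We take $(\beta_1,\beta)=(2,1)$.
\end{itemize}

\textbf{The estimate.} Let $\|\cdot\|$ be the norm of $H^K(\partial\Omega)$ at fixed $\delta$. For $0<\eta<\delta_1$ put
\[
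w:=\max\{1,(\eta/\delta)^\gamma\},\qquad N:=\sup_{\delta\le\delta_1}w^{-1}\big(\|f\|+\vartheta^{-1}\|Df\|\big).
\]
The number $N$ is finite because $f,Df\in\cH^{K+1}\subset\vartheta\delta^{-\gamma}\cY^{K+1}$. The function $q:=(D-\beta\vartheta)f$ satisfies $\delta^{\beta_1}q\to0$. We integrate \eqref{factor} from $0$, using that $\vartheta$ and $\delta^\gamma w$ are nondecreasing, and find
\[
\|q\|\lesssim\big(\|g/\vartheta\|_{\cY^K}+\theta N\big)\,\vartheta w\qquad(\delta\le\delta_1),
\]
where $\theta\to0$ as $\delta_1\to0$. With $E(\delta,s):=\exp(-\beta\int_\delta^s\vartheta\frac{ds'}{s'})$ we have
\[
f(\delta)=E(\delta,\delta_1)f(\delta_1)-\int_\delta^{\delta_1}E(\delta,s)q(s)\frac{ds}s.
\]
The integral $\int_\delta^{\delta_1}E\vartheta\frac{ds}s$ is at most $1/\beta$ if $\beta>0$. If $\beta=0$, it is bounded because $\vartheta$ is then a positive power of $\delta$. As $w$ is nonincreasing, we conclude that
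\[
N\lesssim\|f(\delta_1)\|+\|g/\vartheta\|_{\cY^K}+\theta N,
\]
with a constant independent of $\eta$ and $\delta_1$. We fix $\delta_1$ so small that the last term is absorbed, and let $\eta\to0$. Then $\|f\|+\vartheta^{-1}\|Df\|$ is bounded. Equation \eqref{ode} and its $D$-derivatives bound the remaining derivatives in \eqref{goal}.
\end{proof}

\subsection{The Spectrum at the Source-Type Solution}\label{sec:spec}
Here $\sigma=1$, $m=h^n$, and $h_*=U$. Primes now denote derivatives in $r=|y|$, and we set
\[
b:=-U'/r,\qquad c:=-b'/r,\qquad c_1:=c'/r.
\]

\begin{lemma}\label{lem:profile}
In $B_1$ we have $b>0$, $c>0$, and $0\le Uc_1\le(n-1)bc$.
\end{lemma}

\begin{proof}
Since $\Delta U=r^2c-db$, equation \eqref{profile} reads $rc'+(d+2)c=U^{1-n}$. Thus
\[
c(r)=\int_0^1s^{d+1}U(sr)^{1-n}\,ds,\qquad c_1(r)=(n-1)\int_0^1s^{d+3}\Big(U^{1-n}\frac bU\Big)(sr)\,ds.
\]
So $c>0$, and $b$ decreases to $b(1)=0$. Hence $b>0$ and $c_1\ge0$. Next, $(b^2-2Uc)'=-2rUc_1\le0$, and $b^2-2Uc\to0$ as $r\uparrow1$. Therefore $b^2\ge2Uc$; a similar monotonicity argument appears in \cite{GI} for $d=n=1$. It follows that $(b/U)'=r(b^2-Uc)/U^2\ge0$. Comparing the two integrals now gives the upper bound on $c_1$.
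\end{proof}

We write the Eulerian perturbation as $Wv=b\psi$. The factor $W/b=r^2+kU/b$ lies in $C^\infty(\overline{B_1})+\delta\cS$ and is positive on $\overline{B_1}$. So $v\mapsto\psi$ is an automorphism of each $\cV^K$. Let $L$ be the operator $A$ in the variable $\psi$. Linearizing \eqref{rescaled} with the help of \eqref{profile} gives
\[
bL\psi=\nabla\cdot\big(U^n\nabla\Delta(b\psi)+(n-1)\,y\,b\psi\big).
\]
Using $\Delta b=2c-U^{1-n}$ we define
\begin{equation}\label{mu}
\mu[\psi]:=-\Delta(b\psi)-U^{1-n}\psi=-b\Delta\psi+2c\,(y\cdot\nabla\psi-\psi).
\end{equation}
Since $U^n\nabla(U^{1-n}\psi)=U\nabla\psi+(n-1)yb\psi$, the drift cancels and
\begin{equation}\label{L}
bL\psi=-\nabla\cdot\big(U^n\nabla\mu[\psi]\big)-\nabla\cdot(U\nabla\psi).
\end{equation}
The Hermitian form associated with $\mu$ is
\[
Q(\psi,\tilde\psi):=\int b\psi\,\overline{\mu[\tilde\psi]}=\int\big(b^2\nabla\psi\cdot\nabla\overline{\tilde\psi}-2bc\,\psi\overline{\tilde\psi}\big).
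\]
Let $\Lambda$ be the space of linear functions $\psi=x_0\cdot y$, which represent translations. On $\Lambda$ we have $\mu[\psi]=0$ and $L\psi=\psi$.

\begin{lemma}[Dissipation]\label{lem:diss}
Let $\psi,L\psi\in\cV^0$, and let $\psi$ be smooth in $B_1$ with a finite expansion in spherical harmonics. Then $\Re Q((L-1)\psi,\psi)\ge0$, with equality only for $\psi\in\Lambda$. Moreover, there is $r_0\in(0,1)$, independent of $\psi$, such that $Q(\psi,\psi)\ge0$ whenever $\int_{\{r=r_0\}}\psi=0$.
\end{lemma}

\begin{proof}
Put $e:=y\cdot\nabla\psi-\psi$. By \eqref{mu} and \eqref{L},
\[
\Re Q((L-1)\psi,\psi)=\int U^n|\nabla\mu[\psi]|^2+\mathcal I,\qquad\mathcal I:=\Re\int(U\Delta\psi-be)\,\overline{(b\Delta\psi-2ce)}.
\]
By orthogonality it suffices to consider $\psi=r^\ell\chi(r)Y$, with $\chi$ real and $Y$ a real normalized spherical harmonic of degree $\ell$. Put
\[
N:=d+2\ell,\qquad\Delta_N\chi:=\chi''+\tfrac{N-1}r\chi',\qquad\hat e:=r\chi'+(\ell-1)\chi,\qquad q:=b^2+2Uc.
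\]
In the rest of the proof, integrals without a differential are taken over $(0,1)$ with respect to $r^{N-1}dr$. Then
\[
\mathcal I=\int\big(Ub(\Delta_N\chi)^2-q\,\hat e\,\Delta_N\chi+2bc\,\hat e^2\big).
\]
Because $Ub+q\lesssim\delta\omega$, rule \eqref{ibp} applies at $r=1$. From $(\Delta_N\chi)^2-(\chi''-\chi'/r)^2=Nr^{1-N}(r^{N-2}\chi'^2)'$ and $(Ub)'=-r(b^2+Uc)$ we get
\[
\int Ub(\Delta_N\chi)^2=\int\big(Ub(\chi''-\chi'/r)^2+N(b^2+Uc)\chi'^2\big).
\]
From $q'=2r(Uc_1-2bc)$ we get
\begin{align*}
-\int q\,\hat e\,\Delta_N\chi&=\int\Big(\big(\ell-\tfrac N2\big)q\chi'^2+q'\big(\tfrac r2\chi'^2+(\ell-1)\chi\chi'\big)\Big)\\
&=\int\Big(\big(\ell-\tfrac N2\big)q\chi'^2+(Uc_1-2bc)\big(\hat e^2-(\ell-1)^2\chi^2\big)\Big).
\end{align*}
Adding up, we arrive at
\begin{equation}\label{squares}
\mathcal I=\int\Big(Ub\big(\chi''-\tfrac{\chi'}r\big)^2+\big((\tfrac N2+\ell)b^2+2\ell Uc\big)\chi'^2+Uc_1\hat e^2+(\ell-1)^2(2bc-Uc_1)\chi^2\Big).
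\end{equation}
By Lemma~\ref{lem:profile} we have $Uc_1\ge0$ and $2bc-Uc_1\ge(3-n)bc>0$. So $\mathcal I\ge0$, and $\mathcal I=0$ forces $\chi'=0$ and $(\ell-1)\chi=0$. This proves the first assertion.

For the second, note that $Q(\psi,\psi)=\int(b^2\chi'^2+2(\ell-1)bc\chi^2)$, which is nonnegative for $\ell\ge1$. For $\ell=0$ let $\zeta:=r^2-\frac{d\,b}{2c}$. By Lemma~\ref{lem:profile}, $\zeta'\ge2r$. Since $\zeta(0)<0<\zeta(1^-)$, there is exactly one zero $r_0$. Furthermore, $(r^db^2)'=-2bc\,\zeta\,r^{d-1}$. If $\chi(r_0)=0$, the Cauchy--Schwarz inequality gives $\chi(r)^2\le\zeta(r)\int_{r_0}^r\chi'^2/\zeta'\,ds$. Fubini's theorem on either side of $r_0$ then yields
\[
\int2bc\,\chi^2\le\int\frac{r}{\zeta'}\,b^2\chi'^2\le\frac12\int b^2\chi'^2.\qedhere
\]
\end{proof}

\begin{proposition}[Spectral gap]\label{prop:spec}
For all $d\ge1$ and $1\le n<3$ there is $\nu_0>0$ such that the spectrum of $A$ in $\{\Re\lambda<1+\nu_0\}$ is $\{0,1\}$. The eigenvalue $0$ is algebraically simple, with eigenfunction $v=1$. The eigenvalue $1$ is semisimple, with eigenspace $\frac bW\Lambda$.
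\end{proposition}

\begin{proof}
Constant $\phi$ gives the steady states $e^{4\phi/n}U(e^{-\phi}\,\cdot)$, so $A1=0$. By Proposition~\ref{prop:res}, each left half-plane contains only finitely many eigenvalues of $A$, all of finite multiplicity. Since $\cV^i\subset\cE^{i+1}$, generalized eigenfunctions lie in every $\cV^i$.

Let $\Sigma$ be the spectral subspace of $L$ for $\{\Re\lambda\le1\}$. It is finite-dimensional and invariant under orthogonal maps, so Lemma~\ref{lem:diss} applies to its elements. Both $L$ and $Q$ descend to $\Sigma/\Lambda$, and there $\Re Q((L-1)\psi,\psi)$ is positive definite. Inserting an eigenvector shows that $L$ has no eigenvalue with real part $1$ on the quotient. Hence, for $0\ne\psi\in\Sigma/\Lambda$, the curve $\psi_s:=e^{s(L-1)}\psi$ tends to $0$ as $s\to\infty$. It follows that
\[
Q(\psi,\psi)=-2\int_0^\infty\Re Q((L-1)\psi_s,\psi_s)\,ds<0.
\]
But $Q$ is nonnegative on a subspace of codimension at most one, so $\dim\Sigma/\Lambda\le1$. The eigenfunction for $\lambda=0$ accounts for this dimension.
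\end{proof}

\section{The Nonlinear Problem}\label{sec:nonlinear}
\subsection{Nonlinear Estimates}\label{sec:nonest}

\begin{lemma}\label{lem:nonlin}
Near $0\in\cU$, the maps $\cF:\cU\to\cR$ and $\cF':\cU\to\mathcal L(\cV^K,\cE^K)$ are smooth. In particular
\begin{equation}\label{bilinear}
\|\cF''(v)(w_1,w_2)\|_{\cE^K}\lesssim\|w_1\|_\cU\|w_2\|_{\cV^K}.
\end{equation}
\end{lemma}

\begin{proof}
Since $K>\frac d2$, Moser's inequalities hold uniformly on the shells $\Omega_i$. They give $\cY^K\cY^K\subset\cY^K$, $\cY^K\cH^K\subset\cH^K$, and
\[
\|g_1g_2\|_{\cH^{K+1}}\lesssim\|g_1\|_{\cY^K}\|g_2\|_{\cH^{K+1}}+\|g_1\|_{\cH^{K+1}}\|g_2\|_{\cY^K}.
\]
Thus $\mathcal X:=\cH^{K+1}\cap\cY^K$ is an algebra with $\cS\subset\mathcal X$ and $\mathcal X\cP\subset\cP$. By Moser's composition estimate and Taylor's formula, smooth $\cS$-valued functions define smooth composition operators near $0\in\mathcal X$. By Lemma~\ref{lem:structure} we can write
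\[
P(\cdot,\jet v)=\eps P_0(\cdot,v,\nabla v)+P_1(\cdot,\jet v)\,(\delta\nabla^2v,\delta^2\nabla^3v)
\]
with such functions $P_0$ and $P_1$. For $v\in\cU$ we have $\jet v\in\mathcal X$, while $\eps$, $\delta\nabla^2v$, and $\delta^2\nabla^3v$ lie in $\cP$. So $v\mapsto P(\cdot,\jet v)$ is smooth into $\cP$, and $\cF=-\cT P$ is smooth into $\cR$. Finally, $\cF'(v)w=-\cT(\partial_pP(\cdot,\jet v)\jet w)$, and the coefficient depends smoothly on $v$ in $\cY^K$.
\end{proof}

Put $\Psi(v):=\lambda_0v-\cF(v)$. By Proposition~\ref{prop:lip} and the inverse function theorem, $\Psi$ is a diffeomorphism from a ball $\cO\subset\cU$ around $0$ onto an open subset of $\cR$. We shrink $\cO$ so that Proposition~\ref{prop:res}, for our fixed $K$, remains valid for $-\cF'(v)$, $v\in\cO$, in place of $A$. The set $\cO':=\Psi(\cO)\cap\cV^K$ is open in $\cV^K$. The smooth map
\[
\cG:=\Psi^{-1}:\cO'\to\cU
\]
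parametrizes exactly the compatible data in $\cO$.

\begin{proof}[Proof of Lemma~\ref{lem:data}]
Since $\nabla h_*/W\in\nabla\delta+\delta\cS$ and $h_*/W\in\delta\cS$, the map $V\mapsto W^{-1}\nabla\cdot(h_*V)$ is bounded from $\cV^{K+1}$ to $\cV^K$.

(i) We may assume $\sigma=0$. By \eqref{symbols}, $V_*$ is the limit in $\cS$ of fields $V_i\in C^\infty(\overline\Omega)$. Then $z_i:=W^{-1}\nabla\cdot(h_*V_i)\in\cV^K$ tends to $\Psi(0)$ in $\cR$. So $\cG(z_i)\to0$.

(ii) By \eqref{chain}, $J(v)/h_*$ is a sum of terms $c(y,v,\dots,\nabla^3v)\,q(y)$ with smooth $c$. Here $q$ is $1$, or $h_*^{n-1}\partial_\delta\Delta h_*$, or an element of $\delta\eps^{-1}\cS$ or of $\kappa\rho^{3-n}\cS$. It suffices to check that $q\in\cV^{K+1}$. For the last two types this follows from $\int\omega\eps^{-2}<\infty$, which holds for $n>\frac76$, and from $\int\omega\rho^{6-2n}\delta^{-2}<\infty$, which holds for $n<\frac{12}5$. Modulo $\delta\eps^{-1}\cS$, the function $h_*^{n-1}\partial_\delta\Delta h_*$ is smooth on $\overline\Omega$, except that for $n=\frac32$ it may carry a polynomial in $|\ln\delta|^{-1}$ as a factor. Such a factor is admissible because $\int\omega\delta^{-2}|\ln\delta|^{-4}<\infty$.
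\end{proof}

If $v$ solves \eqref{CP}, then $z:=\Psi(v)=\lambda_0v-\partial_tv$ formally solves
\begin{equation}\label{zeq}
\partial_tz=\cN(z):=\Psi'(\cG(z))\big(\lambda_0\cG(z)-z\big).
\end{equation}

\begin{lemma}\label{lem:sector}
The map $\cN:\cO'\to\cE^K$ is smooth. Each $\cN'(z)$ generates an analytic semigroup on $\cE^K$ with domain $\cV^K$.
\end{lemma}

\begin{proof}
Smoothness follows from Lemma~\ref{lem:nonlin}. With $v=\cG(z)$ and $w=\Psi'(v)^{-1}\zeta$ we compute
\begin{equation}\label{Nprime}
\cN'(z)\zeta=\cF'(v)\zeta-\cF''(v)(w,\cF(v)).
\end{equation}
Here $\|w\|_\cU\lesssim\|\zeta\|_{\cV^K}$ and $\|w\|_{\cV^K}\lesssim\|\zeta\|_{\cE^K}$. The functions $q_\lambda:=\lambda(\lambda+A)^{-1}\cF(v)$ lie in $\cU$ by Proposition~\ref{prop:lip}. They converge to $\cF(v)$ in $\cV^K$ as $\lambda\to\infty$, because $A$ is densely defined. By \eqref{bilinear} and the symmetry of $\cF''$,
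\[
\|\cF''(v)(w,\cF(v))\|_{\cE^K}\lesssim\|\cF(v)-q_\lambda\|_{\cV^K}\|\zeta\|_{\cV^K}+\|q_\lambda\|_\cU\|\zeta\|_{\cE^K}.
\]
So the last term in \eqref{Nprime} is a perturbation of the generator $\cF'(v)$ with relative bound zero.
\end{proof}

\subsection{Proof of the Main Results}
We use two results on fully nonlinear parabolic equations. Let $X_1\subset X_0$ be densely embedded Banach spaces. Let $\cN$ be a smooth map from an open subset of $X_1$ to $X_0$, such that each $\cN'(z)$ generates an analytic semigroup on $X_0$ with domain $X_1$.
\begin{itemize}
\item[(L1)] For every initial value in this set, $\partial_tz=\cN(z)$ has a solution in $C([0,T];X_1)\cap C^1([0,T];X_0)\cap C^\infty((0,T];X_1)$. The time $T>0$ is locally uniform, and $z(0)\mapsto z(t)$ is locally Lipschitz in $X_1$ \cite[\S8.1, \S8.3]{Lun}.
\item[(L2)] If $\cN(0)=0$ and the spectrum of $\cN'(0)$ lies in $\{\Re\lambda\le-1\}$, then small initial values give global solutions with $\|z(t)\|_{X_1}\lesssim e^{-3t/4}\|z(0)\|_{X_1}$ \cite[Theorem~9.1.2]{Lun}.
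\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
\textbf{Existence.} By Lemma~\ref{lem:sector} and (L1), equation \eqref{zeq} has a solution with $z(0)=\Psi(v^{(0)})$. Put $v:=\cG(z)\in C([0,T];\cO)$. We have
\[
z(t')-z(t)=\Big(\int_0^1\Psi'\big(sv(t')+(1-s)v(t)\big)\,ds\Big)\big(v(t')-v(t)\big).
\]
As $t'\to t$, the operator in parentheses converges in norm to the isomorphism $\Psi'(v(t)):\cV^K\to\cE^K$. Hence $v\in C^1([0,T];\cV^K)$ and
\[
\partial_tv=\Psi'(v)^{-1}\cN(z)=\lambda_0v-z=\cF(v).
\]
Assertion (3) follows from (L1) and the smoothness of $\cG$.

\textbf{The free-boundary problem.} By Sobolev's embedding, $\partial_tv$ and $\nabla^4v$ are continuous in $[0,T]\times\Omega$. So \eqref{TFEa} holds pointwise. Condition \eqref{TFEb} follows from $h\circ X\sim\rho$ and $|\nabla h|\circ X\lesssim\rho/\delta$.

For \eqref{TFEc} we integrate $\nabla\cdot J=-W\partial_tv$ in $\delta$, starting at $0$. Since $J\in\frac\rho\eps\vartheta\cY^K$, the tangential divergence contributes $O(\delta\rho\vartheta/\eps)=o(\rho)$. The function $\partial_tv$ is continuous on $\overline\Omega$, and $W=\partial_\delta h_*+O(\rho)$. So $J\cdot\nabla\delta/h_*\to-\partial_tv$ uniformly at $\partial\Omega$. For the normal field $\tilde{\mathbf n}:=(\nabla X)^{-\mathsf T}\nabla\delta$ we compute
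\[
e^{k\phi}\det\nabla X\ \big((j/h)\circ X-\partial_tX\big)\cdot\tilde{\mathbf n}=\frac{J\cdot\nabla\delta}{h_*}-(\xi\cdot\nabla\delta)\,\partial_tv.
\]
The right-hand side tends to $0$, which is \eqref{TFEc}.

\textbf{Uniqueness.} Let $\tilde v$ be a second solution as in (2), and put $w:=v-\tilde v$. Since $\omega\in L^1$, we have $w\in C([0,T];\cV^0)\cap C^1([0,T];\cE^0)$. As long as $|\jet v|,|\jet\tilde v|\le r_1$, Lemma~\ref{lem:structure} gives $\|\partial_tw+Aw\|_{\cE^0}\lesssim r_1\|w\|_{\cV^0}$. For a fixed small $r_1$, Lemmas~\ref{lem:H} and~\ref{lem:garding} then yield
\[
\tfrac12\tfrac d{dt}\|w\|_W^2=\langle W\partial_tw,Hw\rangle\le\lambda_0\|w\|_W^2.
\]
We may assume that $|\jet v|\le r_1/2$ on $\cO$. By continuity and Gr\"onwall's lemma, if the two solutions agree up to some time, they agree a little longer. Hence $v=\tilde v$.

\textbf{Smoothness.} We use Angenent's parameter trick \cite{Ang}. For $s=(s_Z)_{Z\in\cZ}$ with $|s|\le1$, let $\Xi_s$ be the time-one map of $\sum s_ZZ$. Composition with $\Xi_s$ is uniformly bounded on $\cU$. We may therefore assume $\cO$ so small that $\Psi$ is injective on a ball containing $\cO\circ\Xi_s^{-1}$ for all $s$. The map
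\[
\Psi_s(v):=\Psi(v\circ\Xi_s^{-1})\circ\Xi_s
\]
has the structure used in Lemma~\ref{lem:nonlin}, with coefficients that are smooth in $s$ with values in $\cS$. So $(s,v)\mapsto\Psi_s(v)\in\cR$ is smooth. The implicit function theorem and the injectivity of $\Psi$ show that, for small $s$, $v(t)\circ\Xi_s\in\cU$ is a smooth function of $s$ and of $z(t)\circ\Xi_s\in\cV^K$.

Suppose that $z\in C^\infty((0,T];\cV^{K+i})$, which holds for $i=0$ by (L1). Then $z\circ\Xi_s\in\cV^K$ is smooth in $t$ and $C^i$ in $s$. The same follows for $v\circ\Xi_s\in\cU\subset\cV^{K+1}$. Differentiating at $s=0$ gives $v\in C^\infty((0,T];\cV^{K+i+1})$. Since $z=\lambda_0v-\partial_tv$, assertion (4) follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
\textbf{Global existence.} Put $\lambda_1:=d(3-n)$ and $\hat\kappa(\tau):=\kappa e^{-\lambda_1\tau}$. If $\lambda_1\le1$, then $\kappa=0$ and we omit this variable. Equation \eqref{rescaled} reads $\partial_\tau v=\cF_{\hat\kappa}(v)$. The map $\Psi(v,\hat\kappa):=\lambda_0v-\cF_{\hat\kappa}(v)$ is affine in $\hat\kappa$ and vanishes at $(0,0)$. As before we solve $\Psi(v,\hat\kappa)=z$ for $v=\cG(z,\hat\kappa)$, and consider
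\begin{equation}\label{system}
\partial_\tau z=\partial_v\Psi\,(\lambda_0v-z)-\lambda_1\hat\kappa\,\partial_{\hat\kappa}\Psi,\qquad\partial_\tau\hat\kappa=-\lambda_1\hat\kappa.
\end{equation}

Since $1\in\cM$, the mass functional $M(e):=\langle We,1\rangle$ is continuous on $\cE^0$, and it vanishes on the range of $\cT$. Hence $M(z)=\lambda_0M(v)$, and the right-hand side of the first equation lies in $\ker M$. So we may pose \eqref{system} in $X_0:=(\cE^K\cap\ker M)\times\R$, with $X_1:=(\cV^K\cap\ker M)\times\R$.

By \eqref{Nprime}, the linearization of \eqref{system} at $0$ is triangular with diagonal entries $-A$ and $-\lambda_1$. It generates an analytic semigroup, and so do the nearby linearizations. As $M(1)>0$, the restriction to $\ker M$ removes the eigenvalue $0$ of $A$. By Proposition~\ref{prop:spec}, (L2) applies. It gives a global solution with
\[
\|z(\tau)\|_{\cV^K}+\hat\kappa(\tau)\lesssim\mathfrak e\,e^{-3\tau/4}.
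\]
The passage from $z$ to $v$ and $h$, and the proof of uniqueness, are as for Theorem~\ref{thm:wp}.

\textbf{Asymptotics.} Fix $0<\nu<\min\{\nu_0,\frac12,\gamma\}$, and also $\nu<\lambda_1-1$ if $\lambda_1>1$. The nonlinear part of \eqref{system} is $O(\mathfrak e^2e^{-3\tau/2})$ in $X_0$. We split Duhamel's formula with the spectral projection at the semisimple eigenvalue $-1$. This gives $z_1\in\ker(A-1)$ of size $O(\mathfrak e)$ such that
\[
\|z-e^{-\tau}z_1\|_{\cE^K}\lesssim\mathfrak e\,e^{-(1+\nu)\tau}.
\]
In $\cU$ we have $v=(\lambda_0+A)^{-1}z+O(\hat\kappa+\|z\|_{\cV^K}^2)$. By Propositions~\ref{prop:res} and~\ref{prop:spec} there is therefore $x_0=O(\mathfrak e)$ with
\begin{equation}\label{expansion}
\Big\|v-\frac bW\,\frac{x_0\cdot y}R\Big\|_{\cV^K}\lesssim\mathfrak e\,R^{-1-\nu}.
\end{equation}

On $\partial B_1$ we have $b/W=1$. The radial function of the contact line is thus $Re^\phi=R+x_0\cdot y+O(\mathfrak eR^{-\nu})$ in $H^K(\partial B_1)$. That of the sphere $\{|x-x_0|=R\}$ is $R+x_0\cdot y+O(\mathfrak eR^{-1})$. This proves the statement on the contact line.

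Finally, $U\in C^{1,\nu}(\R^d)$ because $\nu<\gamma$. For $y\in B_1$, Taylor's formula and \eqref{expansion} give
\[
u(\tau,e^\phi y)-U\Big(e^\phi y-\frac{x_0}R\Big)=W\phi-b\,\frac{x_0\cdot y}R+O(\mathfrak eR^{-1-\nu})=O(\mathfrak eR^{-1-\nu}).
\]
A point $y$ with $u(\tau,y)=0$ satisfies $|y|\ge1-O(\mathfrak e/R)$, so that $U(y-x_0/R)=O(\mathfrak eR^{-1-\nu})$ there as well. This proves \eqref{height}.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}
The splitting \eqref{L} has a nonlinear origin, which we did not use in the proofs. Define $F$ and $G$ on the range of $U$ by $F'(U)=\Delta U$ and $G(U)=|y|^2$. Then $u^nF''=\frac12uG'$, and for $\kappa=0$ equation \eqref{rescaled} takes the form
\[
\partial_\tau u=\nabla\cdot\big(u^n\nabla(F'(u)-\Delta u)\big)+\tfrac12\nabla\cdot\big(u\nabla(|y|^2-G(u))\big).
\]
The first term is a thin-film flow with an artificial disjoining pressure. The second is a confined flow of porous-medium type. Each has $U$ as a steady state, and $Q$ is the second variation of $\int\frac12|\nabla u|^2+F(u)$. For $n=1$ the second flow is the porous-medium equation with exponent $\frac32$, whose link to the thin-film equation underlies \cite{CT,MMS,MS}. For $n\ne1$ we lose the symmetry of the linearization, but by \eqref{squares} both flows still dissipate $Q$. The two signs needed in that identity come from $n\ge1$ and $n<3$.

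For $d=1$, the weight $\omega$ corresponds to the mean of the four indicial roots in \cite{GW}, which is the center of the symmetric interval in the coercivity criterion used there. For $n>\frac32$, the number $\beta$ in \eqref{factor} is the exponent of the first singular correction found in that paper. At $n=\frac32$ the factor $D-|\ln\delta|^{-1}$ takes the place of $D-\beta$, and the resonance needs no further treatment.

\begin{thebibliography}{99}
\bibitem{Ang} S.~B. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 115:91--107, 1990.
\bibitem{AG02} L.~Ansini and L.~Giacomelli. Shear-thinning liquid films: macroscopic and asymptotic behaviour by quasi-self-similar solutions. \emph{Nonlinearity}, 15:2147--2164, 2002.
\bibitem{AG04} L.~Ansini and L.~Giacomelli. Doubly nonlinear thin-film equations in one space dimension. \emph{Arch. Ration. Mech. Anal.}, 173:89--131, 2004.
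\bibitem{BPW} F.~Bernis, L.~A. Peletier, and S.~M. Williams. Source type solutions of a fourth order nonlinear degenerate parabolic equation. \emph{Nonlinear Anal.}, 18:217--234, 1992.
\bibitem{BW} A.~J. Bernoff and T.~P. Witelski. Linear stability of source-type similarity solutions of the thin film equation. \emph{Appl. Math. Lett.}, 15:599--606, 2002.
\bibitem{CT} J.~A. Carrillo and G.~Toscani. Long-time asymptotics for strong solutions of the thin film equation. \emph{Comm. Math. Phys.}, 225:551--571, 2002.
\bibitem{Deg} S.~Degtyarev. Classical solvability of the multidimensional free boundary problem for the thin film equation with quadratic mobility in the case of partial wetting. \emph{Discrete Contin. Dyn. Syst.}, 37:3625--3699, 2017.
\bibitem{FB} R.~Ferreira and F.~Bernis. Source-type solutions to thin-film equations in higher dimensions. \emph{European J. Appl. Math.}, 8:507--524, 1997.
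\bibitem{GGKO} L.~Giacomelli, M.~V. Gnann, H.~Kn\"upfer, and F.~Otto. Well-posedness for the Navier-slip thin-film equation in the case of complete wetting. \emph{J. Differential Equations}, 257:15--81, 2014.
\bibitem{GKO} L.~Giacomelli, H.~Kn\"upfer, and F.~Otto. Smooth zero-contact-angle solutions to a thin-film equation around the steady state. \emph{J. Differential Equations}, 245:1454--1506, 2008.
\bibitem{G15} M.~V. Gnann. Well-posedness and self-similar asymptotics for a thin-film equation. \emph{SIAM J. Math. Anal.}, 47:2868--2902, 2015.
\bibitem{GI} M.~V. Gnann and S.~Ibrahim. Well-posedness and stability of the self-similar profile for a thin-film equation with gravity. arXiv:2602.16549.
\bibitem{GLN} M.~V. Gnann, C.~Lienstromberg, and K.~Nik. Strong solutions and stability for a thin-film equation of shear-thinning fluids with contact line in partial wetting. arXiv:2604.22590.
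\bibitem{GP} M.~V. Gnann and M.~Petrache. The Navier-slip thin-film equation for 3D fluid films: existence and uniqueness. \emph{J. Differential Equations}, 265:5832--5958, 2018.
\bibitem{GW} M.~V. Gnann and A.~C. Wisse. Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime. arXiv:2310.20400.
\bibitem{HS} C.~Huh and L.~E. Scriven. Hydrodynamic model of steady movement of a solid/liquid/fluid contact line. \emph{J. Colloid Interface Sci.}, 35:85--101, 1971.
\bibitem{John} D.~John. On uniqueness of weak solutions for the thin-film equation. \emph{J. Differential Equations}, 259:4122--4171, 2015.
\bibitem{Lun} A.~Lunardi. \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}. Birkh\"auser, 1995.
\bibitem{MMS} D.~Matthes, R.~J. McCann, and G.~Savar\'e. A family of nonlinear fourth order equations of gradient flow type. \emph{Comm. Partial Differential Equations}, 34:1352--1397, 2009.
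\bibitem{MS} R.~J. McCann and C.~Seis. The spectrum of a family of fourth-order nonlinear diffusions near the global attractor. \emph{Comm. Partial Differential Equations}, 40:191--218, 2015.
\bibitem{Seis} C.~Seis. The thin-film equation close to self-similarity. \emph{Anal. PDE}, 11:1303--1342, 2018.
\bibitem{TC} R.~Taranets and M.~Chugunova. Contact-point behaviour and uniqueness of weak solutions to the thin-film equation. arXiv:2612.00506.
\bibitem{WS} D.~E. Weidner and L.~W. Schwartz. Contact-line motion of shear-thinning liquids. \emph{Phys. Fluids}, 6:3535--3538, 1994.
\end{thebibliography}
\end{document}
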